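\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ua}{u_{\mathrm{ap}}}
\newcommand{\np}{\nabla_{\!\psi}}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\pa}{\partial}
\newcommand{\I}{\infty}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\Jbr}[1]{\langle #1\rangle}
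\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Failure of small data scattering for NLS]
{Failure of small data scattering for nonlinear Schr\"odinger equations with critical homogeneous nonlinearity in high space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In dimensions $d\le3$, every small and localized solution of the Schr\"odinger equation with nonlinearity $\pm|u|^\al u$, $2/d\le\al<4/d$, behaves like a free solution, up to a logarithmic phase when $\al=2/d$. We prove that this is false in high dimensions. If $d\ge19$, the focusing equation has solutions which keep a positive amount of mass in a fixed ball for all large times, although their data are smooth, supported in the unit ball, and arbitrarily small in any prescribed $C^m$ norm. This holds for $\al=2/d$ and for an interval of short range powers. For $\al=2/d$, the uniform $t^{-d/2}$ decay estimate for small data fails for both signs as soon as $d\ge9$. The cause is radiation emitted where the solution nearly vanishes.
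\end{abstract}
\maketitle

\section{Introduction}

This paper concerns small solutions of the initial value problem
\begin{equation}\label{eq:NLS}\tag{NLS}
 i\pa_tu+\Delta u=\lambda F(u),\qquad u(0)=u_0,
\end{equation}
on $\R^{1+d}$, where $F(u)=|u|^\al u$, $\lambda=\pm1$ and $2/d\le\al<4/d$. Solutions with $L^2$ data are global (see \cite{C}). The power $\al=2/d$ is critical for scattering, and the expected asymptotic profile in that case is
\begin{equation}\label{eq:profile}
 (2it)^{-\frac d2}e^{i\frac{|x|^2}{4t}}\,\widehat{u_+}\Big(\frac x{2t}\Big)
 \exp\Big(-\frac{i\lambda}2\Big|\widehat{u_+}\Big(\frac x{2t}\Big)\Big|^{\frac2d}\log t\Big).
\end{equation}
Ozawa \cite{O} and Ginibre and Ozawa \cite{GO} constructed solutions with a prescribed profile of this form for $d\le3$. Masaki and Miyazaki \cite{MM} and Masaki, Miyazaki and Uriya \cite{MMU} extended the construction to general homogeneous nonlinearities. As explained in \cite{MMU}, the low differentiability of the nonlinearity is a serious difficulty already for $d=3$. For recent work on the final state problem, see \cite{KM,SW}.

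The converse question is whether every small, smooth and localized datum leads to such a behavior. Hayashi and Naumkin \cite{HN} proved that it does for $d\le3$, together with the estimate
\begin{equation}\label{eq:decay}
 \norm{u(t)}_{L^\I}\le Ct^{-\frac d2},\qquad t\ge1,
\end{equation}
uniformly for $u_0$ in a small ball of a weighted Sobolev space. For $\al>2/d$ one expects scattering to a free solution. This too is known for $d\le3$ \cite{CW,GOV,NO}. For $d\ge4$, the small data results in these papers and in \cite{CCDW} stop at a power strictly larger than $2/d$.

There are two kinds of results which reach the power $2/d$ in all dimensions. Tsutsumi and Yajima \cite{TY} proved scattering in $L^2$ for all $\al>2/d$ in the defocusing case $\lambda=1$. Cazenave and Naumkin \cite{CN1,CN2} treated both signs and all $\al\ge2/d$ for rapidly oscillating data which are bounded from below by a power of $\Jbr x$. Their solutions avoid the value $u=0$, where $F$ is not smooth. Zeros of a solution are known to limit its regularity \cite{CDW,PT}. To our knowledge, it has remained open whether they can change its large time behavior.

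We show that they can. In high dimensions, no smallness assumption in a weighted Sobolev space implies scattering or modified scattering for the focusing equation when $\al$ is at or near $2/d$.

\subsection{Main results}

Let $\mathcal D$ be the set of radial functions in $C_c^\I(\{|x|<1\})$.

\begin{theorem}[Small solutions which do not disperse]\label{thm:1}
Let $\lambda=-1$, $d\ge19$ and
\begin{equation}\label{eq:range}
 \frac2d\le\al<\min\Big\{\frac3{d+1},\ \frac{\sqrt{97}-9}8\Big\}.
\end{equation}
For any $m\in\N$ and $\eps_0>0$ there exists $u_0\in\mathcal D$ with $\norm{u_0}_{C^m}<\eps_0$ such that the solution of \eqref{eq:NLS} satisfies
\begin{equation}\label{eq:main}
 \liminf_{t\to\I}\int_{|x|\le L}|u(t,x)|^2dx>0
\end{equation}
for some $L>0$.
\end{theorem}

The estimate \eqref{eq:decay} breaks down in lower dimensions, and for either sign.

\begin{theorem}[Failure of the uniform decay estimate]\label{thm:2}
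Let $\lambda=\pm1$, $d\ge9$ and $\al=2/d$. For any $m\in\N$, $\eps_0>0$ and $C_0>0$ there exists $u_0\in\mathcal D$ with $\norm{u_0}_{C^m}<\eps_0$ such that the solution of \eqref{eq:NLS} satisfies
\[
 \sup_{t\ge1}t^{\frac d2}\norm{u(t)}_{L^\I}>C_0 .
\]
\end{theorem}

\begin{remark}
A function of modulus $(2t)^{-d/2}|\widehat{u_+}(x/2t)|$ with $u_+\in L^2$ tends to zero in $L^2_{\rm loc}$. Hence the solution in Theorem \ref{thm:1} is not asymptotic in $L^2$ to a free solution, to \eqref{eq:profile}, or to such a profile with any other real phase correction.
\end{remark}

\begin{remark}
Wide ground states are small in $L^2(\Jbr x^{2s}dx)$ when $s<2/\al-d/2$, which is the familiar obstruction to small data scattering (see \cite{CW}). It disappears for larger $s$. In contrast, Theorem \ref{thm:1} gives a sequence of data which tends to zero in $C_c^\I$.
\end{remark}

\begin{remark}
The interval \eqref{eq:range} is nonempty for $d\ge19$ and equals $[\frac2d,\frac3{d+1})$ for $d\ge28$. We do not claim that the numbers $9$ and $19$ are optimal, and we prove nothing for $4\le d\le8$. Our data are finely tuned, so the theorems say nothing about typical small data.
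\end{remark}

\subsection{Strategy}

Set
\[
 p=1+\al,\qquad \beta=\frac{d\al}2,\qquad \theta=1-2\al-\frac{3\al}p,\qquad \sigma=\theta+1-\beta .
\]
We first describe the mechanism informally. Consider an outgoing wave $\eps t^{-d/2}e^{i|x|^2/4t}v$. Suppose that, at a large time $R$ and near a sphere of radius comparable to $R$, the amplitude $v$ is close to
\[
 R^{-2}(1+\xi^2+2i\tau),
\]
where $(\tau,\xi)$ are time and radial coordinates moving with the wave. This polynomial solves the free equation on the line. Since $F$ is not a polynomial, the Fourier transform of $F(1+\xi^2+2i\tau)$ need not vanish on the characteristic parabola, and in fact it does not. Thus the nonlinearity radiates at all velocities, including zero.

At low frequencies the source acts as a surface measure of density $(\eps R^{-d/2-2})^p$. After spreading over a ball of radius $R$, the emitted wave has height $R^{-1}(\eps R^{-d/2-2})^p$. This equals the height $R^{-2/\al}$ of a ground state of width $R$ when $\eps=R^{-\sigma/\al}$, which is small if $\sigma>0$. With many concentric spheres we can approximate the ground state itself.

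To state this precisely, we rescale so that the spheres have radius of order one. The emission then takes place at time $1/R$. Let
\[
 \mL=i\pa_t+\Delta,\quad U(t)=e^{it\Delta},\quad J=x+2it\nabla,\quad [z]=|z|+|Jz|,
\]
and $\Sigma=\{z\in H^1;\ xz\in L^2\}$. Let $\sm_a$ be the uniform probability measure on $\{|x|=a\}$. We assume throughout that
\begin{equation}\label{eq:H}
 \beta\ge1,\qquad \al<\tfrac14,\qquad \sigma>0,\qquad 2\sigma+\theta>\tfrac14-\al .
\end{equation}
In particular $0<\sigma\le\theta<1$. The condition \eqref{eq:range} means that $\beta\ge1$, $p/2<2-\beta$ and $\theta>1/2$, and it implies \eqref{eq:H}. For $\al=2/d$ we have $\sigma=\theta=1-\frac4d-\frac6{d+2}$. This is $1/99$ for $d=9$ and at least $1/10$ for $d\ge10$, so \eqref{eq:H} also holds in Theorem \ref{thm:2}.

Both theorems rest on the following proposition.

\begin{proposition}\label{prop:main}
Assume \eqref{eq:H}. Let $m\in\N$ and $\sm=\sum_{j=1}^nb_j\sm_{a_j}$, where $b_j>0$ and $0<a_1<\dots<a_n$ are rational. Let $R\to\I$ through values such that $e^{iRa_j^2/4}=1$ for all $j$, and put
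\[
 \eta=\frac\sigma{4m+4},\qquad t_1=R^{\eta-2},\qquad t_2=R^{200},\qquad A=R^{2+\frac3p}.
\]
For large $R$ there are radial functions $\ua\in C([t_1,t_2];\Sigma)$ and $f,e\in L^1(t_1,t_2;\Sigma)$ with
\[
 \mL\ua=\lambda F(\ua)-if+e
\]
and the following properties. The constants do not depend on $R$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $|J\ua|\lesssim|\ua|\lesssim A(Rt)^{-d/2}\exp(-|x|/(Rt))$, and $\ua$ has no zeros.
\item $\norm{[e]}_{L^1_tL^2_x}\lesssim R^{1/2-\theta}\log R$.
\item $\norm{[f]}_{L^1_{t,x}}\lesssim1$ and $\norm{[f]}_{L^1_tL^2_x}\lesssim R^{1/2}$. On the support of $f$ we have $|t-1/R|\le R^{-3/2}$ and $|x|\simeq1$.
\item With $S_j=\{R^2|t-1/R|+R\,||x|-a_j|\le\log R\}$,
\[
 \iint_{S_j}f\,dxdt\to b_j,\qquad \iint_{(\bigcup S_j)^c}|f|\,dxdt\to0 .
\]
\item There are $\mu_R\simeq R^{\eta-1}$ and $u_{0,R}\in\mathcal D$ with $\norm{u_{0,R}}_{C^m}\to0$ such that $\phi_R=\mu_R^{-2/\al}u_{0,R}(\cdot/\mu_R)$ satisfies $\norm{[\phi_R-\ua]}_{L^2}\le R^{-1}$ at $t=t_1$.
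\end{enumerate}
\end{proposition}

We shall often use that
\begin{equation}\label{eq:A}
 R^4\le A=R^{4+2\al+\theta}\le R^5,\qquad A^\al=R^{1-\theta},\qquad A^p=R^{2p+3}.
\end{equation}
By (i), $\ua$ is a small potential, although its mass is large:
\begin{equation}\label{eq:pot}
 \int_{t_1}^{t_2}\norm{\ua}_{L^\I}^\al dt\lesssim R^{-\sigma}\log R .
\end{equation}
Therefore $u-\ua$ evolves almost as a solution with initial value $\sm$. We choose $\sm$ close to the ground state in a weak sense, and use an almost monotone energy to show that the resulting bump survives.

Section \ref{sec:pre} collects the tools. In Section \ref{sec:abst} we deduce the theorems from Proposition \ref{prop:main}, which is proved in Section \ref{sec:main}. The strength of the emission is computed in Appendix \ref{sec:app}.

\section{Preliminaries}\label{sec:pre}

We write $\norm\cdot_r$ for the norm of $L^r(\R^d)$. We use the Strichartz estimates for all pairs $(q,r)$ with $2/q=d/2-d/r$ and $2\le q\le\I$ \cite{KT}. If $u_0\in\Sigma$, then $u\in C(\R;\Sigma)$, $u$ is bounded in $H^1$, and $u$ and $Ju$ have finite Strichartz norms on bounded intervals \cite{C}. We fix a smooth $\varphi:[0,\I)\to[0,1]$ which equals $1$ on $[0,1]$ and $0$ on $[2,\I)$, and set $P_\Lambda=\varphi(|\nabla|/\Lambda)$.

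\subsection{Estimates on nonlinearity}

\begin{lemma}\label{lem:F}
For $0<\al\le1$ we have $[F(z)]\lesssim|z|^\al[z]$ and
\begin{align}
 |F(a+z)-F(a)-F(z)|&\lesssim|a|^\al|z|,\label{eq:F1}\\
 |J(F(a+z)-F(z))|&\lesssim|a|^\al|Jz|+(|a|+|z|)^\al|Ja|,\label{eq:F2}\\
 [F(a+z)-F(a)-F(z)]&\lesssim|a|^{\al-1}[a][z]\qquad(a\ne0).\label{eq:F3}
\end{align}
The same holds if $J$ is replaced by $R^{-1}\nabla$.
\end{lemma}

\begin{proof}
The derivative $F'=(F_z,F_{\bar z})$ is homogeneous of degree $\al$ and smooth away from $0$. Hence
\[
 |F'(a+z)-F'(a)|\lesssim\min\{|z|^\al,|a|^{\al-1}|z|\}.
\]
The left side of \eqref{eq:F1} is at most $C|z|\int_0^1|F'(a+\tau z)-F'(\tau z)|d\tau$, which gives \eqref{eq:F1}. The other bounds follow from $JF(z)=F_z(z)Jz-F_{\bar z}(z)\overline{Jz}$, or from the chain rule.
\end{proof}

\subsection{Two linear estimates}

\begin{lemma}\label{lem:speed}
Let $z$ be supported at distance at least $\ell>0$ from an open set $E$. If $\Lambda\ge1$ and $8|t|\Lambda\le\ell$, then for any $N$
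\[
 \norm{P_\Lambda U(t)z}_{H^2(E)}\le C_{N,\ell}\Lambda^{-N}\norm z_2,\qquad
 \norm{U(t)z}_{L^2(E)}\le C_{N,\ell}\Lambda^{-N}\norm z_{H^N}.
\]
\end{lemma}

\begin{proof}
For $|x|\ge\ell$ and $|\xi|\le2\Lambda$ we have $|x-2t\xi|\ge|x|/2$. By integration by parts, the kernel of $P_\Lambda U(t)$ and its first two derivatives are $O(\Lambda^{d+2}(\Lambda|x|)^{-k})$ on $|x|\ge\ell$ for every $k$. This gives the first bound. For the second, add $\norm{(1-P_\Lambda)z}_2\lesssim\Lambda^{-N}\norm z_{H^N}$.
\end{proof}

Let $\mathcal A\subset\R^d\setminus\{0\}$ be a compact annulus. We call a finite measure $\nu$ on $[0,1]\times\mathcal A$ \emph{spherical} if it is rotation invariant, or is $y_i/|y|$ times a rotation invariant measure. Put
\[
 \mS\nu(t,x)=\int_{t'<t}(4\pi i(t-t'))^{-\frac d2}e^{i\frac{|x-y|^2}{4(t-t')}}d\nu(t',y).
\]
For a function $f$ this is $\int_0^tU(t-t')f(t')dt'$, so that $\mL\mS f=if$ and $J\mS f=\mS Jf$. The Fourier transforms of $\sm_1$ and $y_i\sm_1$ are $O(\Jbr\xi^{-(d-1)/2})$. Hence
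\begin{equation}\label{eq:K}
 |\mS\nu(t,x)|\le C_{\mathcal A}\int_{t'<t}K(t-t',x)\,d|\nu|,\qquad K(t,x)=t^{-\frac d2}\Jbr{x/t}^{-\frac{d-1}2}.
\end{equation}

Let $T\ge1$, and let $q\ge1$, $r$ and $\gamma$ satisfy
\begin{equation}\label{eq:qr}
 \frac12<\gamma_0:=\frac d2-\frac dr<\frac1q,\qquad \frac dr<\gamma<\frac{d-1}2 .
\end{equation}
We define
\[
 \norm z_Y=\norm z_{L^q(0,T;L^r)}+\sup_{t\ge1,\,x}\frac{|z|}{\Xi},\qquad
 \Xi=t^{-\frac d2}\min\Big\{\frac{\Jbr x}t,\Big(\frac{\Jbr x}t\Big)^{-\gamma}\Big\}.
\]

\begin{lemma}\label{lem:Y}
Let $\nu_k$ be spherical measures with bounded total variation and $\int d\nu_k=0$. Suppose that $\nu_k$ is supported in $[0,\tau_k]\times\mathcal A$, where $\tau_k\to0$, and that $\nu_k\to0$ as distributions. Then $\norm{\mS\nu_k}_Y\to0$.
\end{lemma}

\begin{proof}
Fix $\tau\in(0,1)$ and $M\ge2$. The kernel of $\mS$ is $(4\pi it)^{-d/2}e^{i|x|^2/4t}$ times
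\[
 \Big(1-\frac{t'}t\Big)^{-\frac d2}\exp\Big(i\,\frac{|x|^2t'/t-2x\cdot y+|y|^2}{4(t-t')}\Big).
\]
If $t\ge\tau$ and $\Jbr x\le Mt$, this factor is Lipschitz on $[0,\tau/2]\times\mathcal A$ with constant $C_{\tau,M}\Jbr x/t$. By the Arzel\`a--Ascoli theorem, the integrals of $1$-Lipschitz functions against $\nu_k$ tend to zero uniformly. Hence $|\mS\nu_k|\le o(1)t^{-d/2}\Jbr x/t$ uniformly in this region.

By \eqref{eq:K}, $|\mS\nu_k|\lesssim K$ for $t\ge\tau$ and large $k$. If $t\ge1$ and $\Jbr x\ge Mt$, then $K\lesssim M^{\gamma-(d-1)/2}\,\Xi$. So the second part of the norm tends to zero.

Since $\norm{K(t)}_r=Ct^{-\gamma_0}$, the norm in $L^q(\tau,T;L^r)$ tends to zero by dominated convergence. The norm in $L^q(0,\tau;L^r)$ is $O(\tau^{1/q-\gamma_0})$ by \eqref{eq:K} and Minkowski's inequality.
\end{proof}

\subsection{An almost monotone energy}

Fix a smooth, radial and convex $\Psi$ with $\Psi=0$ for $|y|\le1$ and $\nabla\Psi=y/2$ for $|y|\ge2$. Put $\psi(t,x)=\Psi(x/\sqrt t)$ and $\np=\nabla-i\nabla\psi$. Then
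\begin{equation}\label{eq:np}
 |\np z-(2it)^{-1}Jz|\lesssim t^{-\frac12}|z| .
\end{equation}
The functional
\[
 H[w](t)=\norm{\np w}_2^2-\frac2{p+1}\norm w_{p+1}^{p+1}
\]
agrees with the energy near the origin and with the pseudo-conformal energy far away. Adding localized mass and momentum terms to the energy is an idea used for multi-solitons in \cite{MMT}. Combining a localized virial identity with the radial Sobolev inequality is due to Ogawa and Tsutsumi \cite{OT}.

\begin{lemma}\label{lem:H}
Assume \eqref{eq:range}. Let $w\in C_t\Sigma$ be a radial solution of $\mL w=-F(w)+\mE$ on a compact interval in $[1,\I)$, where $\mE\in L^1_t\Sigma$. Put $M=1+\norm{w(t)}_2$. Then $H[w]$ is absolutely continuous, and at almost every time at which $H[w]\le0$ we have
\begin{equation}\label{eq:H1}
 \norm{\np w}_2+\norm w_{p+1}\le CM^2,\qquad\int_{|x|\ge\sqrt t}|w|^{p+1}dx\le Ct^{-\frac14}M^3,
\end{equation}
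and
\begin{multline}\label{eq:H2}
 \frac d{dt}H[w]\le-\frac2t\int_{|x|\ge2\sqrt t}|\np w|^2dx+Ct^{-\frac54}M^3\\
 +2\int\big(|\np\mE||\np w|+|\mE||w|^p\big)dx .
\end{multline}
Here $C$ depends only on $d$ and $\al$.
\end{lemma}

\begin{proof}
Let $W=e^{-i\psi}w$. The first bound in \eqref{eq:H1} follows from $H\le0$ and the inequality $\norm W_{p+1}^{p+1}\lesssim\norm W_2^{p+1-\beta}\norm{\nabla W}_2^\beta$. The second follows from the radial Sobolev inequality $|x|^{d-1}|W|^2\lesssim\norm W_2\norm{\nabla W}_2$ and $(d-1)\al\ge1$.

With $b=\pa_t\psi+|\nabla\psi|^2$ we have
\[
 \pa_tW=i(\Delta W+F(W))-(2\nabla\psi\cdot\nabla+\Delta\psi)W-ibW-ie^{-i\psi}\mE .
\]
Therefore
\begin{align*}
 \frac d{dt}H={}&-4\int\nabla^2\psi(\nabla W,\nabla\overline W)+\int\Delta^2\psi\,|W|^2+\frac{2\al}{p+1}\int\Delta\psi\,|W|^{p+1}\\
 &+2\Im\int W\,\nabla b\cdot\nabla\overline W+2\Im\int\big(\np\mE\cdot\overline{\np w}-\mE\overline{F(w)}\big).
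\end{align*}
This is a sum of the energy identity and of virial identities, and it is justified for solutions in $\Sigma$ by the usual regularization \cite{C}. Now $\nabla^2\psi\ge0$, and $\psi=0$ for $|x|\le\sqrt t$. For $|x|\ge2\sqrt t$ we have $\nabla^2\psi=(2t)^{-1}\mathrm{Id}$ and $b=0$. Moreover $|\Delta\psi|\lesssim t^{-1}$, $|\Delta^2\psi|\lesssim t^{-2}$ and $|\nabla b|\lesssim t^{-3/2}$. Together with \eqref{eq:H1}, this gives \eqref{eq:H2}.
\end{proof}

\section{The solution around the approximate profile}\label{sec:abst}

In this section we admit Proposition \ref{prop:main}. Let $u$ solve the equation with $u(t_1)=\phi_R$. The solution with initial value $u_{0,R}$ is then
\begin{equation}\label{eq:scale}
 \mu_R^{2/\al}u(t_1+\mu_R^2t,\mu_Rx),
\end{equation}
so it is enough to study $u$. By (i) and \eqref{eq:A},
\begin{equation}\label{eq:pot2}
 |\ua|^\al\lesssim R^{-\theta}t^{-1}e^{-\al|x|/(Rt)}\qquad\text{for }t\ge\frac1{2R}.
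\end{equation}

\subsection{Proof of Theorem \ref{thm:2}}

Take $\sm=b\,\sm_1$ with $b>0$. Let $\tau=R^{-98/99}$ and $S=L^\I_tL^2_x\cap L^2_tL^{2d/(d-2)}_x$ on $[t_1,2\tau]$. Write
\[
 u=\ua+z,\qquad z=\mS f+w .
\]
By (iii), $\norm{\mS f}_S\lesssim R^{1/2}$. By \eqref{eq:F1}, $|\mL w|\lesssim|\ua|^\al|z|+|z|^p+|e|$. The Strichartz estimates, H\"older's inequality in time, \eqref{eq:pot}, (ii) and (v) give
\[
 \norm w_S\lesssim R^{-\theta}(\log R)(R^{\frac12}+\norm z_S)+\tau^{\frac12}\norm z_S^p .
\]
Since $\theta\ge1/99$ and $\al<1/4$, a continuity argument shows that $\norm z_S\lesssim R^{1/2}$ and
\begin{equation}\label{eq:wsmall}
 \norm w_S\lesssim R^{\frac12-\frac1{99}}\log R=o(\tau^{-\frac12}).
\end{equation}

Let $(t,x)$ lie in the cylinder $\mathcal C=[\tau,2\tau]\times\{|x|\le\tau\}$. For $(t',y)\in S_1$,
\[
 \frac{|x-y|^2}{4(t-t')}=\frac{|x-y/|y||^2}{4(t-1/R)}+O\Big(\frac{\log R}{R\tau}\Big).
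\]
As $f$ is radial, (iii) and (iv) yield
\[
 (4\pi t)^{\frac d2}|\mS f(t,x)|=b\,\Big|\int e^{-i\frac{x\cdot y}{2(t-1/R)}}d\sm_1(y)\Big|+o(1)\ge b\cos1-o(1).
\]
Also $t^{d/2}|\ua|\lesssim AR^{-d/2}=R^{-\theta/\al}$. The constant function $\tau^{-d/2}$ has norm comparable to $\tau^{-1/2}$ in $L^2_tL^{2d/(d-2)}_x(\mathcal C)$. In view of \eqref{eq:wsmall}, we obtain
\[
 \sup_{\tau\le t\le2\tau}(t-t_1)^{\frac d2}\norm{u(t)}_\I\ge c_db
\]
for large $R$. Since $2/\al=d$, the quantity under the supremum is preserved by \eqref{eq:scale}, and the corresponding times $(t-t_1)/\mu_R^2$ exceed $1$. It remains to choose $b>C_0/c_d$. \qed

\subsection{Proof of Theorem \ref{thm:1}}

Let $Q>0$ be the radial ground state of $\Delta Q-Q+Q^p=0$. It decays exponentially, $|\nabla Q|\lesssim Q$, and
\[
 -E_0:=\norm{\nabla Q}_2^2-\frac2{p+1}\norm Q_{p+1}^{p+1}<0
\]
because $\al<4/d$ (see \cite{C}). We shall choose a large $T$, a small $\eps$, the measure $\sm$, and a large $R$, in this order. Unless indicated, constants in this subsection depend only on $d$ and $\al$.

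By \eqref{eq:range} we can fix $\gamma_0>1/2$ with $p\gamma_0<2-\beta$. Then $\tilde\gamma=\beta-p\gamma_0$ lies in $(0,1)$. Define $r$ and $q$ by
\[
 \frac d2-\frac dr=\gamma_0,\qquad\frac pq=1-\frac{\tilde\gamma}2 .
\]
We have $q\gamma_0<1$ and $r<2p$, and we fix $\gamma$ as in \eqref{eq:qr}. The pair $(q/p,r/p)$ is dual to an admissible pair. On bounded intervals, $X=L^q_tL^r_x$ contains the Strichartz space $L^{2/\gamma_0}_tL^r_x$.

\medskip
\emph{Step 1. Choice of the spheres.}
Take a nonnegative radial $Q_0\in C_c^\I(\R^d\setminus\{0\})$ with $\norm{\Jbr x(Q-Q_0)}_2\le\eps$. Riemann sums in the radial variable give measures $\sm$ as in Proposition \ref{prop:main}, supported in a fixed annulus and of mass $\int Q_0$, which converge weakly to $Q_0\,dx$. By Lemma \ref{lem:Y} we can fix $\sm$ so that
\[
 \norm{\mS(\delta_0\otimes(\sm-Q_0))}_Y+\norm{\mS(\delta_0\otimes x(\sm-Q_0))}_Y\le\frac\eps2 .
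\]

Apply the proposition to this $\sm$, and put $c_R=\iint f/\int Q_0$. By (iv), $c_R\to1$ and $f\to\delta_0\otimes\sm$ as distributions. Hence also $Jf\to\delta_0\otimes x\sm$. By (iii), Lemma \ref{lem:Y} applies to $f-c_R\delta_0\otimes\sm$ and to the components of $Jf-c_R\delta_0\otimes x\sm$; the latter have zero integral because they are odd. Thus, for large $R$,
\begin{equation}\label{eq:V}
 \mV:=\mS f-c_RU(t)Q_0\qquad\text{satisfies}\qquad\norm{[\mV]}_Y\le\eps .
\end{equation}

Write $u=\ua+z$ and $z=\mV+w$. Then $\mL w=-F(z)+\mE_1$, where by \eqref{eq:F3} and (i)
\[
 [\mE_1]\le\mP\,([w]+[\mV])+[e],\qquad\mP=C_{\sm,m}|\ua|^\al .
\]
Set
\[
 \omega(t)=\norm\mP_\I+\norm{\mP[\mV]}_2+\norm{[e]}_2,\qquad\kappa=\tfrac12\min\{\sigma,\theta-\tfrac12\}>0 .
\]
We claim that, for large $R$,
\begin{equation}\label{eq:omega}
 \int_{t_1}^{t_2}\omega\,dt\le R^{-\kappa}.
\end{equation}
By \eqref{eq:pot} and (ii), only $\mP[\mS f]$ has to be considered. Since $K(t,x)\le t^{-1/2}|x|^{-(d-1)/2}$, we have
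\[
 \norm{e^{-\al|x|/(Rt)}K(t-t')}_2\lesssim(Rt)^{\frac12}(t-t')^{-\frac12}.
\]
Hence \eqref{eq:K}, \eqref{eq:pot2} and (iii) give
\[
 \norm{\mP[\mS f]}_{L^1_tL^2_x}\le C_{\sm,m}R^{\frac12-\theta}\sup_{t'\simeq1/R}\int_{t'}^{t_2}\frac{dt}{\sqrt{t(t-t')}}\le C_{\sm,m}R^{\frac12-\theta}\log R .
\]
This proves \eqref{eq:omega}.

\medskip
\emph{Step 2. The interval $[t_1,T]$.}
Let $w_*=e^{it}Q$, $\tilde w=w-w_*$ and $k=\tilde w+\mV$. By (v), $\norm{[\tilde w(t_1)]}_2\le C\eps$ for large $R$. We have
\[
 \mL\tilde w=F(w_*)-F(w_*+k)+\mE_1 .
\]
Since $[w_*]\le C_T\Jbr xQ$, Lemma \ref{lem:F} gives
\[
 [F(w_*+k)-F(w_*)]\le C_T(Q^{\frac12}+|k|)^\al[k].
\]
Apply the Strichartz estimates to $\tilde w$ and $J\tilde w$ on a subinterval $[\tau,\tau']$. With $S=L^\I_tL^2_x\cap X$, we get
\begin{multline*}
 \norm{[\tilde w]}_S\le C_T\Big(\norm{[\tilde w(\tau)]}_2+R^{-\kappa}(1+\norm{[\tilde w]}_S)\\
 +\big(\norm{Q^{\frac12}}_X+\eps+\norm{[\tilde w]}_S\big)^\al\big(\eps+\norm{[\tilde w]}_S\big)\Big).
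\end{multline*}
Split $[t_1,T]$ into intervals on which $C_T\norm{Q^{1/2}}_X^\al\le1/4$. Their number depends only on $T$. A continuity argument on each of them gives $\norm{[\tilde w(T)]}_2\le C_T\eps$, if $\eps$ is small and $R$ is large.

Since $H[w_*](T)\to-E_0$ as $T\to\I$, we conclude from \eqref{eq:np} and the Sobolev inequality that
\begin{equation}\label{eq:atT}
 H[w](T)\le-\tfrac34E_0,\qquad\norm{w(T)}_2\le2\norm Q_2,
\end{equation}
provided that $T$ is large and $\eps$ is small depending on $T$.

\medskip
\emph{Step 3. The interval $[T,t_2]$.}
Now write $\mL w=-F(w)+\mE_1+\mE_2$ with $\mE_2=F(w)-F(w+\mV)$, and let $M=1+\norm{w(t)}_2$. Since $r<2p<2/(1-\al)$ and $\beta\ge1$, \eqref{eq:V} implies
\begin{gather}
 \norm\mV_\I^\al+\norm{[\mV]^p}_2+\norm{[\mV]}_{\frac2{1-\al}}\lesssim\eps^\al t^{-1},\label{eq:V1}\\
 |\mV|^\al\lesssim t^{-1-\frac\al2}\qquad\text{for }|x|\le2\sqrt t .\label{eq:V2}
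\end{gather}
By Lemma \ref{lem:F} and \eqref{eq:np},
\begin{align*}
 |\mE_1|+|\np\mE_1|&\lesssim\mP(|w|+|\np w|+[\mV])+[e],\\
 |\mE_2|&\lesssim|\mV|^\al|w|+|\mV|^p,\\
 |\np\mE_2|&\lesssim|\mV|^\al|\np w|+t^{-\frac12}\big(|\mV|^\al|w|+[\mV]^p+|w|^\al[\mV]\big).
\end{align*}
These bounds show in particular that $\mE_1+\mE_2\in L^1_t\Sigma$. They also give $M'\le\norm{\mE_1+\mE_2}_2\lesssim(\omega+\eps^\al t^{-1})M$. By \eqref{eq:omega} and \eqref{eq:atT}, for small $\eps$,
\begin{equation}\label{eq:M}
 M(t)^5\le Ct^{\kappa_1},\qquad\kappa_1=\min\Big\{\frac\al4,\frac\kappa{400}\Big\}.
\end{equation}

We estimate the last integral in \eqref{eq:H2} at times when $H[w]\le0$, using \eqref{eq:H1}. By the Sobolev inequality, $\norm{\np\mE_1}_2+\norm{\mE_1}_{p+1}\lesssim\omega M^2$. So $\mE_1$ contributes $O(\omega M^5)$. For $\mE_2$, we obtain from \eqref{eq:V1} and \eqref{eq:V2} that
\begin{align*}
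 \int|\np\mE_2||\np w|&\lesssim\frac{\eps^\al}t\int_{|x|\ge2\sqrt t}|\np w|^2+t^{-1-\frac\al2}M^4+t^{-\frac32}M^3,\\
 \int|\mE_2||w|^p&\lesssim t^{-1-\frac\al2}M^5+t^{-\frac54}M^3+\norm\mV_\I^\al\norm\mV_{\frac2{1-\al}}M^p .
\end{align*}
The first term on the right is absorbed by the negative term in \eqref{eq:H2}. Hence
\[
 \frac d{dt}H[w]\le C\big(t^{-1-\frac\al2}+\omega\big)M^5 .
\]
By \eqref{eq:omega} and \eqref{eq:M}, the integral of the right side over $[T,t_2]$ is at most $C(T^{-\al/4}+R^{-\kappa/2})$. We choose $T$ and $R$ so that this is less than $E_0/4$. By continuity, $H[w]\le-E_0/2$ on $[T,t_2]$.

\medskip
\emph{Step 4. The interval $[t_2,\I)$.}
By (i) and (iii), $u-w=\ua+\mV$ satisfies $\norm{[u-w]}_2\le R^6$ for large $R$. At $t=t_2$, \eqref{eq:np} and the Gagliardo--Nirenberg inequality, whose exponent is $\beta/(p+1)\ge1/3$, give
\[
 \norm{\np(u-w)}_2+\norm{u-w}_{p+1}\lesssim R^6t_2^{-\frac16}\le R^{-20}.
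\]
The corresponding norms of $w$ are $O(R)$ by \eqref{eq:H1} and \eqref{eq:M}. Hence $H[u](t_2)\le-E_0/3$.

Apply Lemma \ref{lem:H} to $u$, with $\mE=0$ and $M\lesssim R^6$. As long as $H[u]\le0$, its total increase after the time $t_2$ is at most $CR^{18}t_2^{-1/4}=o(1)$. So $H[u](t)\le-E_0/4$, and therefore
\[
 \norm{u(t)}_{p+1}^{p+1}\ge\frac{E_0}4\qquad\text{for all }t\ge t_2 .
\]
Finally, $u$ is radial and bounded in $H^1$. By the radial Sobolev inequality, at least half of this integral comes from a fixed ball. Interpolating with the bound in $L^{2d/(d-2)}$, we obtain \eqref{eq:main}. \qed

\section{Proof of Proposition \ref{prop:main}}\label{sec:main}

From now on constants may depend on $m$ and $\sm$, and $R$ is large. We use the pseudo-conformal transform
\[
 \mT v(t,x)=A(Rt)^{-\frac d2}e^{i\frac{|x|^2}{4t}}v(s,y),\qquad s=\frac1{R^2t},\quad y=\frac x{Rt}.
\]
Set $\mL'=-i\pa_s+\Delta_y$ and $g(s)=\lambda A^\al(Rs)^{\beta-2}=\lambda R^{-\sigma}s^{\beta-2}$. Then
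\begin{equation}\label{eq:T}
 \mL\mT v-\lambda F(\mT v)=(Rt)^{-2}\mT(\mL'v-gF(v)),\qquad J\mT v=\frac{2i}R\mT\nabla v .
\end{equation}
Note that $|ds|=(Rt)^{-2}dt$ and $\norm{[\mT v]}_2\simeq A\norm v_*$, where
\[
 \norm v_*=\norm v_2+R^{-1}\norm{\nabla v}_2 .
\]
The interval $[t_1,t_2]$ becomes $I=[R^{-202},s_1]$ with $s_1=R^{-\eta}$, and the time of emission becomes $s_0=1/R$. We have
\begin{equation}\label{eq:g}
 |g|\le s^{-1},\qquad\int_I|g|\,ds\lesssim R^{-\sigma}\log R,\qquad\int_{I\cap\{s\le2s_0\}}|g|\,ds\lesssim R^{-\theta}\log R .
\end{equation}

Let $\delta(y)=\min_j||y|-a_j|$. Fix $\ell_0>0$ with $10\ell_0<\min\{1,a_1\}$ and $20\ell_0<a_{j+1}-a_j$ for all $j$. For $k\le9$, the set $\Omega_k=\{\delta<k\ell_0\}$ is a union of $n$ disjoint annuli. Let $\chi_k$ be a radial cutoff which equals $1$ on $\Omega_k$ and is supported in $\Omega_{k+1}$. Radial functions on $\Omega_k$ obey the one-dimensional Sobolev inequalities, which we use without comment. Finally, put
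\[
 \rho_0(s)=(|s-s_0|+R^{-2})^{\frac12},\qquad\rho(s,y)=(\delta(y)^2+\rho_0(s)^2)^{\frac12},
\]
and fix an integer $N\ge40/\eta$.

\subsection{A first approximation}

Let $c_1,\dots,c_n>0$ be constants, to be chosen in \eqref{eq:cj}. On the $j$-th annulus define
\[
 V_{\rm in}=c_j\big(\delta^2-2i(s-s_0)+R^{-2}\big).
\]
Then $\mL'V_{\rm in}=2c_j(d-1)(|y|-a_j)/|y|$.

Away from the spheres we solve the equation to high order. Let $\phi$ be smooth, radial and positive, equal to $c_j\delta^2$ on the $j$-th part of $\Omega_2\setminus\Omega_1$, and equal to $1$ for large $|y|$. Let $\varpi\ge0$ be smooth and radial, with $\varpi=0$ for $|y|\le a_n+1$ and $\varpi=|y|$ for $|y|\ge a_n+2$. We have
\[
 \mL'e^Z-gF(e^Z)=e^Z(-i\pa_sZ+\mathcal N(Z)),\quad\mathcal N(Z)=\Delta Z+\nabla Z\cdot\nabla Z-ge^{\al\Re Z}.
\]
Define
\[
 Z_0=\log\phi-(\log R)^2\varpi,\qquad Z_{k+1}=Z_0-i\int_{s_0}^s\mathcal N(Z_k)\,ds' .
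\]
The function $Z_0$ is bounded above, its derivatives are $O((\log R)^2)$, and $\int_I(1+|g|)\lesssim R^{-\eta}$. By induction on $k$,
\[
 \sup_I\norm{Z_{k+1}-Z_k}_{C^j}\le C_{j,k}R^{-(k+1)\eta/2}\qquad\text{for all }j .
\]
Moreover $-i\pa_sZ_{k+1}+\mathcal N(Z_{k+1})=\mathcal N(Z_{k+1})-\mathcal N(Z_k)$. We take $Z=Z_N$ and
\[
 V=\chi_1V_{\rm in}+(1-\chi_1)e^Z,\qquad\mR=\mL'V-gF(V).
\]
On $\Omega_2\setminus\Omega_1$, both $V_{\rm in}$ and $e^Z$ are $c_j\delta^2+o(1)$. Hence, for every $k$,
\begin{gather}
 |V|\simeq\rho^2,\quad|\nabla^kV|\lesssim\rho^{2-k}\qquad\text{on }\Omega_9,\label{eq:Va}\\
 |V|\simeq e^{-(\log R)^2\varpi},\quad|\nabla^kV|\lesssim(\log R)^{2k}|V|\qquad\text{outside }\Omega_2,\label{eq:Vb}\\
 \norm{(1-\chi_2)\mR}_{H^1}\lesssim(1+|g|)R^{-10}.\label{eq:Vc}
\end{gather}

\subsection{Correction near the spheres}

We next solve $\mL'h=G$, where
\begin{align*}
 G&=g\chi_4\big(F(V+h)-F(V)\big)-\chi_2\mR=g\chi_4F(V+h)+G_0,\\
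 G_0&=g(\chi_2-\chi_4)F(V)-\chi_2\mL'V .
\end{align*}
Note that $G$ is supported in $\Omega_5$, that $\norm{G_0}_{H^k}\lesssim1+|g|$ for every $k$, and that $|G_0|\lesssim\delta$ on $\Omega_1$. The value $h(s_1)$ will be tuned so that $V+h$ nearly vanishes in the same way as $V$.

For $\ell=2^j/R$, $j\ge0$, put
\[
 F_\ell=\big(\varphi(\rho/\ell)-\varphi(2\rho/\ell)\big)\chi_4F(V+h).
\]
Then $\sum_\ell F_\ell=\chi_4F(V+h)$, and $F_\ell(s)=0$ unless $\rho_0(s)\lesssim\ell\lesssim1$.

\begin{lemma}\label{lem:tame}
If $h(s)$ is radial and $|h|\le|V|/2$ on $\Omega_6$, then for any integer $k\ge2$
\[
 \norm{F_\ell}_{H^k}\lesssim\ell^{2\al}\big(\ell^{\frac52-k}+\norm h_{H^k(\Omega_6)}\big).
\]
If in addition $\norm h_{C^2(\Omega_6)}\le1$, then $\norm{F_\ell}_{H^2}\lesssim\ell^{2\al+1/2}$.
\end{lemma}

\begin{proof}
In the radial variable, the support of $F_\ell(s)$ is covered by $O(1)$ intervals $I'$ of length comparable to $\ell$, which lie in $\Omega_6$ and on which $\rho\simeq\ell$. Let $z$ be the function $\ell^{-2}(V+h)$ on $I'$, rescaled to the unit interval. Its values lie in a fixed compact subset of $\mathbb C\setminus\{0\}$, where $F$ is smooth. Moser's inequality and \eqref{eq:Va} give
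\[
 \norm{F(z)}_{H^k(0,1)}\lesssim1+\norm{z^{(k)}}_{L^2(0,1)}\lesssim1+\ell^{k-\frac52}\norm{\pa_{|y|}^kh}_{L^2(I')}.
\]
Scaling back costs at most a factor $\ell^{2p+1/2-k}$, and both claims follow.
\end{proof}

\begin{lemma}\label{lem:h}
There is a radial solution $h\in C(I;H^N(\R^d))$ of $\mL'h=G$ such that
\begin{gather}
 |h|\le o(1)\rho^2\ \text{ on }\Omega_6,\qquad\norm h_{C^2(\Omega_6)}\le1,\qquad\norm h_2+\int_I\norm G_2\,ds\lesssim1,\label{eq:h1}\\
 \norm{h(s)}_{H^N}+s\norm{G(s)}_{H^N}\lesssim s^{-\frac N2}\qquad\text{for }s\ge2s_0,\label{eq:h2}\\
 \sup_I\norm h_{H^N}+\int_I\Big(\norm G_{H^N}+|g|\sum_\ell\norm{F_\ell}_{H^N}\Big)ds\lesssim A^{-1}R^{N+\frac12}.\label{eq:h3}
\end{gather}
Moreover $h(s_1)=U(s_0-s_1)h_*$, where $h_*\in C_c^\I(\Omega_2)$ is bounded in every $H^k$.
\end{lemma}

\begin{proof}
For $k\in\{3,N\}$ let
\[
 B_k(s)=1+\int_s^{s_1}|g|\,\rho_0^{2\al+\frac52-k}\,ds' .
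\]
We split the integral at $s_0/2$ and $2s_0$. In the three regions we have, respectively, $\rho_0\simeq R^{-1/2}$, $|g|\simeq R^{1-\theta}$, and $\rho_0\simeq\sqrt{s'}$. Using \eqref{eq:g} and \eqref{eq:A}, we find
\begin{equation}\label{eq:B}
 B_3\lesssim1+R^{\frac14-\al-\theta}\log R,\qquad B_N\lesssim R^{N-\frac72-2\al-\theta}=A^{-1}R^{N+\frac12},
\end{equation}
and $B_N(s)\lesssim s^{-N/2}$ for $s\ge2s_0$. By \eqref{eq:H},
\[
 \epsilon_R:=s_1^{\frac12}+R^{-\sigma}(\log R)\sup_IB_3^{\frac12}\to0 .
\]

Let $\mathcal K$ be the set of radial $h\in C(I\times\overline{\Omega_6})$ such that, for all $s\in I$,
\[
 |h|\le\epsilon_R^{1/2}\rho^2,\qquad\norm{h(s)}_{C^2(\Omega_6)}\le1,\qquad\norm{h(s)}_{H^k(\Omega_6)}\le C_*B_k(s)\quad(k=3,N).
\]
It is closed and convex. For a radial function $z$, let $\Pi z$ be $\chi_1$ times the first order Taylor polynomial of $z$ in $|y|$ at the nearest $a_j$. For $h\in\mathcal K$ define
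\[
 D(s)=-i\int_s^{s_1}U(s'-s)G(s')\,ds',\qquad h_*=-\Pi D(s_0),
\]
and $\Phi h=D+U(s_0-s)h_*$. Then $\mL'\Phi h=G$, and $\Phi h(s_0)$ vanishes on the spheres together with its gradient.

We show that $\Phi$ maps $\mathcal K$ to itself. By Lemma \ref{lem:tame}, for any $t$,
\[
 \norm{U(t)F_\ell}_{C^2(\Omega_9)}\lesssim\norm{F_\ell}_{H^2}^{\frac12}\norm{F_\ell}_{H^3}^{\frac12}\lesssim\ell^{2\al}(C_*B_3)^{\frac12}.
\]
We sum over $\ell$ and integrate in time. This gives
\begin{equation}\label{eq:C2}
 \norm{h_*}_{H^k}+\sup_I\norm{\Phi h}_{C^2(\Omega_9)}\le C_kC_*^{\frac12}\epsilon_R\qquad\text{for every }k .
\end{equation}
On $\Omega_1$ we have $|\Phi h(s_0)|\lesssim C_*^{1/2}\epsilon_R\delta^2$, and the equation gives
\[
 |\pa_s\Phi h|\lesssim C_*^{\frac12}\epsilon_R+|g|\rho^{2p}+\delta .
\]
Integrate from $s_0$ to $s$, using that $\rho$ increases with $|s-s_0|$ and that $\delta|s-s_0|\le s_1^{1/2}\rho^2$. We obtain $|\Phi h|\lesssim C_*^{1/2}\epsilon_R\rho^2$ on $\Omega_1$. On $\Omega_6\setminus\Omega_1$ the same bound is contained in \eqref{eq:C2}.

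Next, since $2\al<1/2$, Lemma \ref{lem:tame} gives for $k=3,N$
\begin{equation}\label{eq:Gk}
 \norm G_{H^k}+|g|\sum_\ell\norm{F_\ell}_{H^k}\lesssim1+|g|\big(\rho_0^{2\al+\frac52-k}+C_*B_k\big).
\end{equation}
As $B_k$ is decreasing, we get
\[
 \norm{\Phi h(s)}_{H^k}\le C\big(1+C_*^{\frac12}\epsilon_R+C_*R^{-\sigma}\log R\big)B_k(s).
\]
Thus $\Phi\mathcal K\subset\mathcal K$ if first $C_*$ and then $R$ are large.

For fixed $R$, the functions in $\Phi\mathcal K$ are uniformly Lipschitz, so $\Phi\mathcal K$ is precompact. If a sequence converges uniformly in $\mathcal K$, the corresponding sources $G$ converge in $L^1_sL^2$ and are bounded in $L^1_sH^3$. They therefore converge in $L^1_sH^2$, which shows that $\Phi$ is continuous. Schauder's theorem gives a fixed point, which we extend to $\R^d$ as $\Phi h$. The $L^2$ bounds follow from $|G|\lesssim1+|g|$, and \eqref{eq:h2} and \eqref{eq:h3} follow from \eqref{eq:B} and \eqref{eq:Gk}.
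\end{proof}

\subsection{Estimate of remainders}

The low frequencies of $h$ stay near the spheres, while the high frequencies escape. Let $P=P_{cR}$ with $c=\ell_0/8$, and
\[
 \fe(s)=\begin{cases}R^{-10},&s\ge2s_0,\\ A^{-1}R^{1/2},&s<2s_0.\end{cases}
\]
By \eqref{eq:h2}, \eqref{eq:h3} and \eqref{eq:g},
\begin{equation}\label{eq:e}
 \norm h_{H^N}\lesssim R^N\fe,\qquad A\int_I(1+|g|)\,\fe\,ds\lesssim R^{\frac12-\theta}\log R .
\end{equation}

\begin{lemma}\label{lem:leak}
For $k=0,1,2$ we have
\[
 \norm{\nabla^k(1-P)h}_2+\norm{\nabla^kh}_{L^2(\Omega_4^c)}\lesssim R^k\fe,\qquad\norm{Ph}_{H^2(\Omega_7^c)}\lesssim R^{-10}.
\]
\end{lemma}

\begin{proof}
The bound on $(1-P)h$ is immediate from \eqref{eq:e}. For the others we use
\[
 h(s)=U(s_0-s)h_*-i\int_s^{s_1}U(s'-s)G(s')\,ds' .
\]

Let $n(a)=\sup_I\fe^{-1}\norm h_{L^2(\Omega_a^c)}$, and let $3\le a<a'\le4$. Split $G$ by a cutoff which equals $1$ on $\Omega_a$ and is supported in $\Omega_{(a+a')/2}$. The outer part is $O(|g||h|)$. To the inner part we apply Lemma \ref{lem:speed} with $\Lambda\simeq1/s'$, and to $h_*$ with $\Lambda\simeq1/s_1$. These two contribute at most a constant times
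\[
 s_1^N+\int_s^{s_1}(s')^N\norm{G(s')}_{H^N}ds'\lesssim\fe(s),
\]
by \eqref{eq:h2}, \eqref{eq:h3} and the choice of $N$. Since $\fe$ is nonincreasing,
\[
 n(a')\lesssim1+R^{-\sigma}(\log R)\,n(a).
\]
We start from $n(3)\lesssim R^{10}$ and iterate a fixed number of times to get $n(4)\lesssim1$. This is the case $k=0$, and the cases $k=1,2$ follow by interpolation with \eqref{eq:e}.

The distance from $\Omega_5$ to $\Omega_7^c$ is $2\ell_0$. For $s'\le2s_0$, the first bound of Lemma \ref{lem:speed} applies directly to $PU(s'-s)G(s')$. For $s'\ge2s_0$ take $\Lambda=c/(2s')$. Then $P=P_\Lambda+P(1-P_\Lambda)$, and so
\[
 \norm{PU(s'-s)G(s')}_{H^2(\Omega_7^c)}\lesssim(s')^{N-2}\norm{G(s')}_{H^N}.
\]
The term with $h_*$ is treated in the same way. Altogether we obtain $\norm{Ph}_{H^2(\Omega_7^c)}\lesssim R^{-10}+s_1^{N/2-2}\lesssim R^{-10}$.
\end{proof}

We now define
\begin{gather*}
 v=V+\chi_7Ph,\qquad\ua=i\lambda\mT v,\\
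 f_\ell=\lambda(Rt)^{-2}\mT\big(\chi_7(1-P)gF_\ell\big),\qquad f=\sum_{\ell\le R^{-9/10}}f_\ell,
\end{gather*}
and we define $e$ by the equation in the proposition.

\begin{proof}[Proof of (i)]
By \eqref{eq:h1} and interpolation on intervals of length comparable to $\rho$, we have $|\nabla h|\lesssim\rho$ on $\Omega_5$. Consider
\[
 v-(V+\chi_4h)=(\chi_7-\chi_4)h-\chi_7(1-P)h .
\]
By Lemma \ref{lem:leak}, this function is $O(R^{1/2}\fe)=O(R^{-3})$, and its gradient is $O(R^{-2})$. Since $\rho\ge1/R$, it follows that $|v|\simeq\rho^2$ and $|\nabla v|\lesssim\rho\lesssim R|v|$ on $\Omega_9$. Elsewhere $v=V$. Hence \eqref{eq:Vb} and \eqref{eq:T} give (i).
\end{proof}

\begin{proof}[Proof of (ii)]
Put $G^\flat=G-g\sum_{\ell\le R^{-9/10}}F_\ell$. Since $\chi_7G=G$,
\[
 \mL'v=gF(V)+\mR+G-\chi_7(1-P)G+(\Delta\chi_7+2\nabla\chi_7\cdot\nabla)Ph .
\]
Hence $e=i\lambda(Rt)^{-2}\mT E$, where
\begin{align*}
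 E={}&g\chi_4\big(F(V+h)-F(v)\big)+g(1-\chi_4)\big(F(V)-F(v)\big)\\
 &+(1-\chi_2)\mR+(\Delta\chi_7+2\nabla\chi_7\cdot\nabla)Ph-\chi_7(1-P)G^\flat .
\end{align*}
In the first two terms, the arguments of $F$ differ by $(1-P)h$ and by $\chi_7Ph$, respectively. Since $R^{-1}|\nabla v|\lesssim|v|\lesssim1$, Lemmas \ref{lem:F} and \ref{lem:leak} bound these terms by $C|g|\fe$ in the norm $\norm\cdot_*$. The next two terms are covered by \eqref{eq:Vc} and Lemma \ref{lem:leak}. Finally, Lemma \ref{lem:tame}, \eqref{eq:e} and $N\ge100$ give
\[
 \norm{(1-P)G^\flat}_*\lesssim R^{-N}(1+|g|)\big(R^{\frac{9N}{10}}+\norm h_{H^N}\big)\lesssim(1+|g|)\fe .
\]
So $\norm E_*\lesssim(1+|g|)\fe$, and (ii) follows from \eqref{eq:e}.
\end{proof}

\begin{proof}[Proof of (v)]
Let $a=a_n+3$, and let $\zeta\in C_c^\I(\{|y|<a\})$ be radial and equal to $1$ for $|y|\le a-1$. Put
\[
 \phi_R=i\lambda\mT(\zeta v)(t_1),\qquad\mu_R=aRt_1 .
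\]
By \eqref{eq:Vb}, $\norm{[\phi_R-\ua(t_1)]}_2\lesssim Ae^{-(\log R)^2}$. Since $AR^{d/2-2/\al}=R^{-\sigma/\al}$,
\[
 u_{0,R}(x)=i\lambda a^{\frac2\al}R^{-\frac\sigma\al+\eta\frac{2-\beta}\al}\,e^{ia^2R^\eta|x|^2/4}\,(\zeta v)(s_1,ax).
\]
By Lemma \ref{lem:h}, $h(s_1)$ is bounded in every $H^k$. Hence $(\zeta v)(s_1)$ is smooth, and its $C^m$ norm is $O((\log R)^{2m})$. By the choice of $\eta$,
\[
 \norm{u_{0,R}}_{C^m}\lesssim R^{-\frac\sigma\al+\eta(m+\frac1\al)}(\log R)^{2m}\to0 .\qedhere
\]
\end{proof}

\subsection{Estimates on the main contribution}

\begin{proof}[Proof of (iii)]
If $\ell\le R^{-9/10}$, then $F_\ell$ is supported in $|s-s_0|\le4\ell^2\le4R^{-9/5}$. There $Rt=1+o(1)$ and $|t-1/R|\simeq|s-s_0|$. This gives the statement on the support. By \eqref{eq:h3},
\[
 \norm{[f]}_{L^1_tL^2_x}\lesssim AR^{-N}\int_I|g|\sum_\ell\norm{F_\ell}_{H^N}ds\lesssim R^{\frac12}.
\]
The support of $F_\ell(s)$ has measure $O(\ell)$. By Bernstein's inequality,
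\[
 \norm{(1-P)F_\ell}_1+R^{-1}\norm{\nabla(1-P)F_\ell}_1\lesssim R^{-N}\ell^{\frac12}\norm{F_\ell}_{H^N}.
\]
We integrate in time and use Lemma \ref{lem:tame}, \eqref{eq:h3} and \eqref{eq:A}:
\begin{equation}\label{eq:fl}
\begin{aligned}
 \norm{[f_\ell]}_{L^1_{t,x}}&\lesssim A^pR^{-N}\ell^{\frac52+2\al}\big(\ell^{\frac52-N}+A^{-1}R^{N+\frac12}\big)\\
 &\lesssim(R\ell)^{2p+3-N}+R^{\frac32}\ell^{\frac52}.
\end{aligned}
\end{equation}
The sum of the right side over $M/R\le\ell\le R^{-9/10}$ is $O(M^{-1}+R^{-3/4})$ for any $M\ge1$. Taking $M=1$ completes the proof.
\end{proof}

\begin{proof}[Proof of (iv)]
In view of the last estimate, we may replace $f$ by $\sum_{\ell\le M/R}f_\ell$ with $M$ dyadic, and let first $R\to\I$ and then $M\to\I$. This truncated sum is generated by
\[
 G_M=g\,\varphi(R\rho/M)\chi_4F(V+h).
\]
The function $G_M$ is supported in $\rho\le2M/R$, and $A\norm{G_M}_{L^1_{s,y}}\le C_M$ by \eqref{eq:A}. The kernel of $P$ decays rapidly at scale $1/R$, and $x=y+O(M^2/R)$ at the relevant points. Hence the $L^1$ norm of the truncated sum outside $\bigcup S_j$ tends to zero.

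Let $\chi_{7,j}$ be the part of $\chi_7$ on the $j$-th annulus. The integral of the truncated sum over $S_j$ is, up to $o(1)$,
\[
 \lambda A\iint(Rs)^{-\frac d2}e^{i\frac{|y|^2}{4s}}\chi_{7,j}\,(1-P)G_M\,dyds .
\]
On the support of the integrand, the gradient of the phase has modulus at least $a_1R/20$, whereas the symbol of $P$ is supported in $|\xi|\le a_1R/40$. Thus $\norm{P(e^{i|y|^2/4s}\chi_{7,j})}_\I\to0$ by integration by parts, and we may replace $1-P$ by $1$.

Now substitute $|y|=a_j+\xi/R$ and $s=s_0-\tau/R^2$, and put $k=a_j/2$. For bounded $(\tau,\xi)$,
\[
 \frac{|y|^2}{4s}=\frac{Ra_j^2}4+k\xi+k^2\tau+o(1),\qquad V+h=c_jR^{-2}\big(1+\xi^2+2i\tau+o(1)\big),
\]
where we used \eqref{eq:h1}. Moreover $e^{iRa_j^2/4}=1$ and $\lambda Ag=R^{2p+3}(1+o(1))$. So the integral converges to $|\mathbb S^{d-1}|a_j^{d-1}c_j^p$ times
\begin{equation}\label{eq:IM}
 \iint_{\R^2}e^{i(k\xi+k^2\tau)}\varphi(\varrho/M)\,F(1+\xi^2+2i\tau)\,d\xi d\tau,\qquad\varrho=(1+\xi^2+|\tau|)^{\frac12}.
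\end{equation}
By Proposition \ref{prop:app} below, \eqref{eq:IM} has a limit $\mathcal I(k)>0$ as $M\to\I$. We choose $c_j$ by
\begin{equation}\label{eq:cj}
 |\mathbb S^{d-1}|\,a_j^{d-1}c_j^p\,\mathcal I(a_j/2)=b_j .
\end{equation}
This proves (iv) and completes the proof of Proposition \ref{prop:main}.
\end{proof}

\appendix
\section{A calculation of a Fourier integral}\label{sec:app}

\begin{proposition}\label{prop:app}
Let $0<\al<1/2$ and $k>0$. As $M\to\I$, the integral \eqref{eq:IM} converges to a positive number $\mathcal I(k)$.
\end{proposition}

\begin{proof}
Let $z=1+\xi^2+2i\tau$, so that $|z|\simeq\varrho^2$. For $a,b\in\mathbb C$ we have $|\pa_\xi^j(z^{-a}\bar z^{-b})|\lesssim\varrho^{-2\Re(a+b)-j}$, locally uniformly in $(a,b)$. Hence
\[
 \mathcal J(a,b)=-k^{-6}\iint e^{i(k\xi+k^2\tau)}\pa_\xi^6(z^{-a}\bar z^{-b})\,d\xi d\tau
\]
is holomorphic for $\Re(a+b)>-3/2$. Note that $F(z)=z^{-a}\bar z^{-b}$ for
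\begin{equation}\label{eq:ab}
 a=-1-\frac\al2,\qquad b=-\frac\al2 .
\end{equation}
Integrate by parts six times in $\xi$ in \eqref{eq:IM}. The terms in which a derivative falls on the cutoff are $O(M^{2p-3})$. So the limit exists and equals $\mathcal J$ at the point \eqref{eq:ab}.

If $\Re a>1$ and $\Re b>1$, we can undo the integration by parts. We insert $z^{-a}=\Gamma(a)^{-1}\int_0^\I e^{-xz}x^{a-1}dx$ and the same formula for $\bar z^{-b}$. Fourier inversion in $\tau$, followed by a Gaussian integral in $\xi$, gives
\[
 \mathcal J(a,b)=\frac{\pi^{3/2}}{\Gamma(a)\Gamma(b)}\int_0^\I x^{b-1}\Theta(x)\,dx=-\frac{\pi^{3/2}}{\Gamma(a)\Gamma(b+1)}\int_0^\I x^b\,\Theta'(x)\,dx,
\]
where
\[
 \Theta(x)=\Big(x+\frac{k^2}2\Big)^{a-1}S^{-\frac12}\exp\Big(-S-\frac{k^2}{4S}\Big),\qquad S=2x+\frac{k^2}2 .
\]
By analytic continuation, the second formula holds in the convex region $\{\Re b>-1,\ \Re(a+b)>-3/2\}$, which contains the point \eqref{eq:ab}. At that point $\Gamma(a)>0$ and $\Gamma(b+1)>0$. Moreover $\Theta'<0$, because $a<1$ and $S^{-1/2}e^{-k^2/4S}$ is nonincreasing for $S\ge k^2/2$. Hence $\mathcal I(k)>0$.
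\end{proof}

\end{document}
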